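\documentclass[11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\mfg}{\mathfrak g}
\newcommand{\mfp}{\mathfrak p}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Tail}{Tail}

\title{Boundary Harnack principle for doubly nonlinear nonlocal parabolic equations in arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider bounded weak solutions of
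\[
\partial_t(|u|^{q-2}u)+\mathrm{P.V.}\int_{\RR^n}|u(x,t)-u(y,t)|^{p-2}(u(x,t)-u(y,t))K(x,y)\,dy=f
\]
that vanish, locally, outside an open set $D$. The kernel is measurable and comparable to $|x-y|^{-n-sp}$, and all $p,q\in(1,\infty)$ and $s\in(0,1)$ are allowed. We prove a boundary Harnack principle with no waiting time and with constants independent of $D$: non-negative solutions are comparable to a single stationary profile, the torsion function. Its stationary case is the uniform boundary Harnack principle for the fractional $p$-Laplacian in arbitrary open sets, which to our knowledge was available only for $p=2$.

For a class of sets containing all Lipschitz domains, we also show that the quotient of a sign-changing solution by the torsion function has a limit at the boundary. The rate is H\"older if $p\ge2$ and logarithmic if $p<2$. The proofs rest on a local comparison principle that requires no barriers.
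\end{abstract}

\tableofcontents

\section{Introduction}

This paper describes the behaviour at the lateral boundary of bounded weak solutions to
\begin{equation}\label{eq:main}
\partial_t(|u|^{q-2}u)+\cL u=f,\qquad
\cL u(x):=\mathrm{P.V.}\int_{\RR^n}|u(x)-u(y)|^{p-2}(u(x)-u(y))K(x,y)\,dy .
\end{equation}
Here $p,q\in(1,\infty)$ and $s\in(0,1)$ are arbitrary, $f$ is bounded, and $K$ is a symmetric measurable function with
\begin{equation}\label{eq:kernel}
\Lambda^{-1}|x-y|^{-n-sp}\le K(x,y)\le\Lambda|x-y|^{-n-sp}.
\end{equation}
The solutions vanish outside an open set $D\subset\RR^n$, and we ask whether they all vanish at the same rate. The rate will be that of the \emph{torsion function} $w_U$ of a bounded open set $U$. This is the solution of $\cL w_U=1$ in $U$ which is zero outside $U$.

\subsection{Main theorems}

Fix a point $(x_o,t_o)$ and numbers $\varrho,M>0$. Write $B_r=B_r(x_o)$ and set
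\[
\theta:=M^{q-p}\varrho^{sp},\qquad I:=[t_o-\theta,t_o],\qquad
\bar w:=\varrho^{-\frac{sp}{p-1}}\,w_{D\cap B_{2\varrho}} .
\]
The number $M$ measures the size of the solution, in the sense that
\begin{equation}\label{eq:size}
|u|\le M\ \text{ and }\ |f|\le M^{p-1}\varrho^{-sp}\ \text{ in }B_{2\varrho}\times I,\qquad
\Tail(u(\cdot,t);B_{2\varrho})\le M\ \text{ for a.e. }t\in I .
\end{equation}
Tails and weak solutions are defined in Subsections \ref{ss:spaces} and \ref{ss:def}. The first theorem makes no assumption on $D$.

\begin{theorem}\label{thm:parabolic}
Let $D\subset\RR^n$ be open. Let $u$ be a weak solution of \eqref{eq:main} in $(D\cap B_{2\varrho})\times I$ that vanishes on $B_{2\varrho}\setminus D$ and satisfies \eqref{eq:size}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is $C=C(n,p,q,s,\Lambda)$ such that
\[
|u|\le CM\bar w\qquad\text{in }B_\varrho\times[t_o-\tfrac12\theta,t_o].
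\]
\item Suppose that $u\ge0$ in $\RR^n\times I$, that $f\ge0$, and that for some $\kappa\in(0,1)$ either
\begin{equation}\label{eq:slice}
\fint_{B_\varrho}u(x,t_o)\,dx\ge\kappa M
\end{equation}
or
\begin{equation}\label{eq:weighted}
f(x,t)+\int_{\RR^n}\frac{u(y,t)^{p-1}}{(\varrho+|y-x_o|)^{n+sp}}\,dy\ge\kappa\frac{M^{p-1}}{\varrho^{sp}}
\qquad\text{for a.e. }(x,t)\in B_{2\varrho}\times I .
\end{equation}
Then there is $c=c(n,p,q,s,\Lambda,\kappa)>0$ such that
\[
u(\cdot,t_o)\ge cM\bar w\qquad\text{in }B_\varrho .
\]
\end{enumerate}
\end{theorem}

Any two solutions as in (ii) are therefore comparable in $B_\varrho$ at the same time $t_o$. For stationary solutions, the parameters $M$ and $\kappa$ disappear.

\begin{theorem}\label{thm:elliptic}
Let $D\subset\RR^n$ be open and let $f\ge0$ be a constant. Let $u\ge0$ in $\RR^n$ solve $\cL u=f$ in $D\cap B_{4\varrho}$ and vanish on $B_{4\varrho}\setminus D$. Put
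\[
N:=\Big(f+\int_{\RR^n}\frac{u(y)^{p-1}}{(\varrho+|y-x_o|)^{n+sp}}\,dy\Big)^{\frac1{p-1}}.
\]
Then, with $C=C(n,p,s,\Lambda)$,
\[
C^{-1}N\,w_{D\cap B_{2\varrho}}\le u\le CN\,w_{D\cap B_{2\varrho}}\qquad\text{in }B_\varrho .
\]
In particular, any two such functions satisfy $u_1(x)u_2(y)\le C^4u_1(y)u_2(x)$ for a.e.\ $x,y\in B_\varrho$.
\end{theorem}

To obtain a boundary limit for $u/\bar w$, we assume that for some $\kappa\in(0,1)$
\begin{equation}\label{eq:geometry}
D\cap B_r\text{ contains a ball of radius }\kappa r\quad\text{and}\quad|B_r\setminus D|\ge\kappa|B_r|\qquad\text{for all }0<r\le\varrho .
\end{equation}
This holds, for suitable $\kappa$ and $\varrho$, at each boundary point of a Lipschitz or NTA domain. The set $D$ need not be connected.

\begin{theorem}\label{thm:quotient}
Let $u$ be as in Theorem \ref{thm:parabolic}, possibly sign-changing, and assume \eqref{eq:geometry}. There are $C$ and $\alpha>0$, depending only on $n,p,q,s,\Lambda,\kappa$, and a number $\psi$ with $|\psi|\le CM$, such that
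\[
|u(x,t)-\psi\,\bar w(x)|\le CM\,\bar w(x)\;\varpi\Big(\frac{|x-x_o|}{\varrho}+\frac{t_o-t}{\theta}\Big)
\qquad\text{in }B_\varrho\times[t_o-\tfrac12\theta,t_o].
\]
Here $\varpi(r)=r^\alpha$ if $p\ge2$, and $\varpi(r)=\big(\log(e+\tfrac1r)\big)^{-\alpha}$ if $1<p<2$.
\end{theorem}

\begin{corollary}\label{cor:liouville}
Assume that \eqref{eq:geometry} holds for all $r>0$, as it does at a boundary point of a Lipschitz epigraph. Then any two non-trivial, non-negative solutions of $\cL u=0$ in $D$ that vanish outside $D$ are constant multiples of each other.
\end{corollary}

\begin{remark}
If $D\subset B_\varrho$, then $\bar w$ is a multiple of $w_D$. Theorem \ref{thm:parabolic} then gives global two-sided bounds for the Dirichlet problem in any bounded open set. The length of $I$ is only a normalisation, since a dilation in time multiplies $K$ and $f$ by a constant.
\end{remark}

\begin{remark}
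Two restrictions should be noted. First, $K$ does not depend on $t$, so that a stationary profile is available. Second, we do not know whether the logarithmic modulus for $p<2$ can be improved when $K$ is merely measurable. For the model kernel, stationary solutions and $C^{1,1}$ domains, a H\"older modulus is known \cite{IM}.
\end{remark}

\subsection{On the development of boundary Harnack principles}

For the fractional Laplacian, the boundary Harnack principle was proved by Bogdan \cite{Bog} in Lipschitz domains and by Song and Wu \cite{SW} in general open sets. Bogdan, Kulczycki and Kwa\'snicki \cite{BKK08} showed that the constant does not depend on the set. They also found the factorisation that Theorem \ref{thm:elliptic} extends to $p\ne2$. More general jump processes are treated in \cite{BKK15,CC}, and operators in non-divergence form by Ros-Oton and Serra \cite{RS19}. These proofs add and subtract solutions, or represent them by kernels.

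For the local $p$-Laplacian, Lewis and Nystr\"om \cite{LN07,LN10} proved the boundary Harnack inequality and the H\"older continuity of quotients in Lipschitz domains. The degenerate $p$-parabolic equation was treated in $C^{1,1}$ cylinders by Avelin, Kuusi and Nystr\"om \cite{AKN}, and there a waiting time appears. Theorems \ref{thm:parabolic} and \ref{thm:elliptic} have no local counterpart. Already for the Laplacian, the principle fails when $D\cap B_{4\varrho}$ is disconnected.

\subsection{A brief history of the problem}

Interior H\"older continuity for \eqref{eq:main} with $q=2$ was obtained in \cite{APT,Liao}. Adimurthi and Modasiya \cite{AM}, whose paper is our starting point, proved it in a part of the mixed singular--degenerate regime. A further part of that regime is covered in \cite{SSY}. For the local equation, the sharp range of H\"older continuity is determined in \cite{CHSL}, where bounded discontinuous solutions are also constructed. Interior Harnack inequalities for \eqref{eq:main} are due to Kassmann and Weidner \cite{KW} in the linear case. Nonlinear versions were proved in \cite{Pra,SSY2}, and in \cite{CDS} for all $q-1<n(p-1)/(n-sp)_+$.

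Less is known at the boundary when $p\ne2$. For stationary solutions, continuity is characterised by a Wiener criterion \cite{KLL}. The closest results to ours are those of Iannizzotto, Mosconi and Squassina \cite{IMS} for $p\ge2$, and of Iannizzotto and Mosconi \cite{IM} for $p<2$. They prove that $u/\operatorname{dist}(\cdot,\partial D)^s$ is H\"older continuous for stationary solutions, when $K=|x-y|^{-n-sp}$ and $D$ is of class $C^{1,1}$. For $p=2$ and smooth domains, the fractional porous medium equation is studied in \cite{BFR}.

We are not aware of an earlier boundary Harnack principle for $\cL$ with $p\ne2$ that allows rough sets or measurable kernels, even for stationary solutions. No interior result for the parabolic equation is used below.

\subsection{Our approach to the boundary behaviour of \eqref{eq:main}}

\begin{enumerate}[label=(\roman*)]
\item A measurable kernel admits no explicit barriers, and for $p\ne2$ a cut-off function cannot be added to a supersolution. We use a local comparison principle instead (Lemma \ref{lem:degiorgi}). Suppose that $V$ is a strict supersolution with margin $\ve$, and that $u$ exceeds $V$ only slightly in a ball. Then $u\le V$ in half of that ball. The mechanism resembles the formation of a dead core in energy methods for free boundary problems \cite{ADS}.

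\item When $p>2$, the energy estimate for $(u-V)_+$ contains the weight $|V(x)-V(y)|^{p-2}$, over which we have no pointwise control. We remove it by also testing the equation for $V$ (Lemma \ref{lem:algebra}).

\item The De Giorgi iteration uses no Sobolev inequality. Its gain comes from the product form of the error term and from $s<1$. As a result, no relation between $p$ and $q$ is needed. For $p\ge2$ the admissible excess is linear in $\ve$, and this yields the H\"older rate.

\item The margin $\ve$ is supplied by the torsion function, or by long jumps to a set where $u$ and $V$ are well separated. The second idea is that of the ``good term'' in \cite{CCV,Coz} and of the superposition arguments in \cite{RS19,IMS}. Time-dependent levels are borrowed from \cite{KW}.

\item The reduction of the oscillation of $u/\bar w$ follows Krylov's scheme, in the nonlocal form of \cite{RS14,IMS}. The cases ``near zero'' and ``away from zero'' of \cite{BDL,AM} are handled together by a normalisation.
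\end{enumerate}

\subsection{Notations}

\begin{enumerate}[label=(\textbf{N\arabic*})]
\item We write $J(a)=|a|^{p-2}a$, $\beta(a)=|a|^{q-2}a$ and $\mfp=\min\{p-1,1\}$.
\item For a function $h$ and points $x,y$, we write $\Delta h=h(x)-h(y)$. The Laplacian does not occur.
\item The \emph{data} are $n,p,q,s,\Lambda$. The positive constants $c,C$ depend on the data and on the parameters indicated, but never on $D$.
\item Suprema are essential suprema. An inequality ``in $B\times I$'' holds for every $t\in I$ and a.e.\ $x\in B$ if both sides are continuous in $t$ with values in $L^q(B)$, and a.e.\ otherwise.
\end{enumerate}

\subsection{Function spaces}\label{ss:spaces}

We use the usual fractional Sobolev spaces $W^{s,p}$, and $W^{s,p}_0(U)$ is the closure of $C_c^\infty(U)$ in $W^{s,p}(\RR^n)$. The space $L^{p-1}_{sp}$ consists of those $h$ with $\int|h|^{p-1}(1+|y|)^{-n-sp}dy<\infty$. We set
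\[
\Tail(h;B_r(x)):=\Big(r^{sp}\int_{\RR^n\setminus B_r(x)}\frac{|h(y)|^{p-1}}{|y-x|^{n+sp}}\,dy\Big)^{\frac1{p-1}},\qquad
\cE(h,\phi):=\frac12\iint J(\Delta h)\,\Delta\phi\,K\,dx\,dy .
\]
Let $\cE_B$ be the same integral taken over $B\times B$. If $\phi$ has compact support in the ball $B$, then
\begin{equation}\label{eq:split}
\cE(h,\phi)=\cE_B(h,\phi)+\int_B\phi(x)\int_{\RR^n\setminus B}J(\Delta h)K\,dy\,dx .
\end{equation}

We call $\phi$ \emph{admissible} for $D\cap B$ if it belongs to $W_0^{s,p}(D)$ and has compact support in $B$. Such a $\phi$ is a limit of functions in $C_c^\infty(D\cap B)$ supported in a fixed compact subset of $B$. We also use a standard lattice property: if $\phi\in W^{s,p}(\RR^n)$ and $|\phi|\le|h|$ for some $h\in W_0^{s,p}(D)$, then $\phi\in W_0^{s,p}(D)$.

\subsection{Definitions}\label{ss:def}

Let $B$ be a ball. A function $v\in W^{s,p}(B)\cap L^{p-1}_{sp}$ \emph{vanishes on} $B\setminus D$ if $\eta v\in W_0^{s,p}(D)$ for all $\eta\in C_c^\infty(B)$. It \emph{solves} $\cL v=f$ in $D\cap B$ if $\cE(v,\phi)=\int f\phi$ for all $\phi\in C_c^\infty(D\cap B)$. In Corollary \ref{cor:liouville}, both properties are required in every ball.

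\begin{definition}
Let $I$ be a compact interval, and let
\[
u\in C(I;L^q(B))\cap L^p(I;W^{s,p}(B))\cap L^\infty(I;L^{p-1}_{sp})
\]
be bounded in $B\times I$. We call $u$ a \emph{weak solution} of \eqref{eq:main} in $(D\cap B)\times I$ if
\begin{equation}\label{eq:weak}
\int_B\beta(u)\phi\,dx\Big|_{\tau_1}^{\tau_2}+\int_{\tau_1}^{\tau_2}\cE(u,\phi)\,dt=\int_{\tau_1}^{\tau_2}\!\!\int_Bf\phi\,dx\,dt
\end{equation}
for all $\tau_1<\tau_2$ in $I$ and all $\phi\in C_c^\infty(D\cap B)$. It \emph{vanishes on} $B\setminus D$ if $u(\cdot,t)$ does so for a.e.\ $t$.
\end{definition}

By density, these identities hold for all admissible $\phi$. The torsion function $w_U$ is the minimiser of $\frac1p\cE(w,w)-\int w$ in $W_0^{s,p}(U)$. By the weak comparison principle, $0\le w_U\le w_{U'}$ whenever $U\subset U'$.

The class of equations is invariant under $u\mapsto-u$ and under the scaling
\begin{equation}\label{eq:scaling}
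\hat u(x,t)=A^{-1}u\big(x_o+rx,\ t_o+A^{q-p}r^{sp}t\big),\qquad \hat f=A^{1-p}r^{sp}f .
\end{equation}
The new kernel $r^{n+sp}K(x_o+rx,x_o+ry)$ again satisfies \eqref{eq:kernel}. We keep the letters $K$, $\cL$ and $D$ after rescaling.

Finally, define
\[
\mfg(u,k):=\int_k^u(\xi-k)_+\,\beta'(\xi)\,d\xi .
\]

\subsection{Auxiliary results}

For $\xi\in\RR$ and $h>0$ we have the elementary inequalities
\begin{equation}\label{eq:J}
c\,h(|\xi|+h)^{p-2}\le J(\xi+h)-J(\xi)\le C\,h(|\xi|+h)^{p-2}\le C\,h^{\mfp}(|\xi|+h)^{p-1-\mfp}.
\end{equation}
For $u>k$ we have (see \cite[Lemma 2.2]{BDL} for $\mfg$)
\begin{equation}\label{eq:beta}
0\le\frac{\beta(u)-\beta(k)}{u-k}\le C(|u|+|k|)^{q-2},\qquad
c\le\frac{\mfg(u,k)}{(|u|+|k|)^{q-2}(u-k)^2}\le C .
\end{equation}

The only regularity results we quote are the following interior estimates for stationary subsolutions. They are the local boundedness theorem and the growth lemma of \cite[Sections 6 and 8]{Coz}; see also \cite{DKP} for $f=0$.

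\begin{theorem}\label{thm:cozzi}
Let $f\ge0$ be a constant. Let $h\in W^{s,p}(B_{4r})\cap L^{p-1}_{sp}$ satisfy $\cE(h,\phi)\le f\int\phi$ for all non-negative $\phi\in C_c^\infty(B_{4r})$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have
\[
\sup_{B_r}h\le C\Big(\fint_{B_{2r}}h_+^p\Big)^{\frac1p}+C\Tail(h_+;B_r)+C(fr^{sp})^{\frac1{p-1}}.
\]
\item For every $\kappa\in(0,1)$ there is $\delta=\delta(n,p,s,\Lambda,\kappa)\in(0,1)$ with the following property. Suppose that $h\le M$ in $B_{4r}$, that $|\{h\le0\}\cap B_{2r}|\ge\kappa|B_{2r}|$, and that
\[
\Tail((h-M)_+;B_{4r})+(fr^{sp})^{\frac1{p-1}}\le\delta M .
\]
Then $h\le(1-\delta)M$ in $B_r$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:sup}
Let $f\ge0$ be a constant. Let $v\ge0$ in $\RR^n$ solve $\cL v=f$ in $D\cap B_{2r}(x_o)$ and vanish on $B_{2r}(x_o)\setminus D$. Then $\cE(v,\phi)\le f\int\phi$ for all non-negative $\phi\in C_c^\infty(B_{2r}(x_o))$, and
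\[
\sup_{B_r(x_o)}v^{p-1}\le Cr^{sp}\Big(f+\int_{\RR^n}\frac{v(y)^{p-1}}{(r+|y-x_o|)^{n+sp}}\,dy\Big).
\]
Moreover, $w_U\le C$ whenever $U\subset B_2$.
\end{lemma}

\begin{proof}
The function $\phi_k=\min\{\phi,kv\}$ is admissible, so $\cE(v,\phi_k)\le f\int\phi$. If $v(x)>v(y)$, then $\Delta\phi_k\ge-|\Delta\phi|$ and $\lim_{k\to\infty}\Delta\phi_k\ge\Delta\phi$. Fatou's lemma gives the first claim.

Write the right-hand side of the second claim as $CN^{p-1}$, and let $S(a)=\sup_{B_a(x_o)}v$. For $r\le a<b\le\frac32r$, apply Theorem \ref{thm:cozzi}(a) on balls of radius $\frac14(b-a)$ centred in $B_a(x_o)$. With Young's inequality, we get
\[
S(a)\le C\Big(\frac r{b-a}\Big)^{\frac np}S(b)^{\frac1p}N^{\frac{p-1}p}+C\Big(\frac r{b-a}\Big)^{\frac n{p-1}}N
\le\frac12S(b)+C\Big(\frac r{b-a}\Big)^{\frac n{p-1}}N .
\]
The usual iteration lemma \cite[Lemma 6.1]{Giu} gives $S(r)\le CN$.

For the last claim, the interaction with $B_3\setminus B_2$ gives $c\int w_U^p\le\cE(w_U,w_U)=\int w_U$. Hence $\|w_U\|_{L^p}\le C$, and we apply the second claim with $D=U$ and $r=2$.
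\end{proof}

\section{Preliminary estimates}

We shall compare a solution with a stationary solution that is multiplied and shifted by functions of time.

\begin{assumption}\label{ass}
Let $B=B_{2\sigma}(x_1)$ and $B'=\overline B_{7\sigma/4}(x_1)$, where $0<\sigma\le1$. Let $I=[t_1,t_2]$ have length at most $1$, and let $L\ge1$.
\begin{enumerate}[label=(\alph*)]
\item $u$ is a weak solution of \eqref{eq:main} in $(D\cap B)\times I$ that vanishes on $B\setminus D$.
\item $v$ is bounded in $B$, vanishes on $B\setminus D$, and solves $\cL v=f_o$ in $D\cap B$ for a constant $f_o$.
\item $V(x,t)=a(t)v(x)+b(t)$, where $a,b\in C^1(I)$ and $b\ge0$.
\item $|u|,|V|\le L$ in $B\times I$. Also $|J(a)f_o|\le L$ and $\Tail(V;B)\le L$ on $I$.
\end{enumerate}
\end{assumption}

In this section and the next, constants may depend on $L$ and $\sigma$. Note that $\cL V=J(a)f_o$ in $D\cap B$ for each $t$. We put $Z:=(u-V)_+$. On the set $\{Z>0\}\cap(B'\times I)$ we define the \emph{margin}
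\begin{equation}\label{eq:H}
H:=J(a)f_o-f+\partial_tV\,\frac{\beta(u)-\beta(V)}{u-V}+\int_{\RR^n\setminus B}\big[J(\Delta u)-J(\Delta V)\big]K(x,y)\,dy ,
\end{equation}
and we set $H=0$ elsewhere.

If $Z\le L\ve(|u|+|V|)$ for some $\ve>0$, then \eqref{eq:beta} and (d) give
\begin{equation}\label{eq:gbounds}
c\,(Z/\ve)^{\max\{q,2\}}\le\ve^{-2}\,\mfg(u,V)\le C\,(Z/\ve)^{\min\{q,2\}}\qquad\text{in }B\times I .
\end{equation}

\subsection{An algebraic inequality}

\begin{lemma}\label{lem:algebra}
For $i=1,2$, let $u_i,V_i\in[-L,L]$ and $\zeta_i\in[0,1]$. Put $z_i=u_i-V_i$ and $Z_i=(z_i)_+$, and write $\Delta h=h_1-h_2$. There are $\mu\ge0$ and $C$, depending only on $p$ and $L$, such that
\begin{multline*}
\big[J(\Delta u)-J(\Delta V)\big]\Delta(Z\zeta^p)+\mu\,J(\Delta V)\,\Delta(Z^2\zeta^pV)\\
\ge-C\big[Z_1Z_2^{\mfp}(\zeta_1-\zeta_2)_+^p+Z_2Z_1^{\mfp}(\zeta_2-\zeta_1)_+^p\big].
\end{multline*}
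\end{lemma}

\begin{proof}
Put $G=J(\Delta u)-J(\Delta V)$, which has the sign of $\Delta z$. The statement is symmetric in the two indices.

\medskip\noindent\textbf{Case $p\le2$.}
Take $\mu=0$ and assume $z_1\le z_2$. The left-hand side can be negative only if $Z_1\zeta_1^p>Z_2\zeta_2^p$. This forces $0<Z_1\le Z_2$ and $\zeta_1>\zeta_2$, and it gives
\[
Z_2-Z_1\le Z_2\big(1-(\zeta_2/\zeta_1)^p\big)\le pZ_2\,\Delta\zeta/\zeta_1 .
\]
By \eqref{eq:J}, $|G|\le C(Z_2-Z_1)^{p-1}$. Also $\Delta(Z\zeta^p)\le pZ_1\zeta_1^{p-1}\Delta\zeta$. Hence $|G|\,\Delta(Z\zeta^p)\le CZ_1Z_2^{p-1}(\Delta\zeta)^p$.

\medskip\noindent\textbf{Case $p>2$.}
By \eqref{eq:J}, we may write $G=k\,\Delta z$, where $k$ is comparable to $(|\Delta V|+|\Delta z|)^{p-2}$. Put $\eta=\zeta^{p/2}$ and $W=Z\eta$. Then
\[
G\,\Delta(Z\zeta^p)\ge k\,\Delta Z\,\Delta(Z\eta^2)=k|\Delta W|^2-\mathcal R,\qquad \mathcal R:=kZ_1Z_2|\Delta\eta|^2 .
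\]
For the second term, Young's inequality and $|\Delta V|^{p-2}\le Ck$ give
\begin{align*}
J(\Delta V)\Delta(W^2V)&=\tfrac12|\Delta V|^p(W_1^2+W_2^2)+\tfrac12J(\Delta V)(V_1+V_2)(W_1+W_2)\Delta W\\
&\ge\tfrac12|\Delta V|^pW_1W_2-C_1k|\Delta W|^2 .
\end{align*}
With $\mu=1/(2C_1)$, the left-hand side in the lemma is therefore at least
\begin{equation}\label{eq:threeterms}
\tfrac12k|\Delta W|^2+\tfrac\mu2|\Delta V|^pW_1W_2-\mathcal R .
\end{equation}

It remains to bound $\mathcal R$. We may assume $Z_1Z_2>0$ and $\zeta_1>\zeta_2$. Let $A=\max\{|\Delta V|,|\Delta Z|\}\le2L$. Then $k\le CA^{p-2}$ and
\[
\mathcal R\le CZ_1Z_2(A\zeta_1)^{p-2}(\Delta\zeta)^2.
\]
Let $\vartheta\in(0,\frac1{4L})$ be small. If $\Delta\zeta\ge\vartheta A\zeta_1$, then $\mathcal R\le C\vartheta^{2-p}Z_1Z_2(\Delta\zeta)^p$, as required. Otherwise $\zeta_2\ge\zeta_1/2$ and $\Delta\eta\le C\vartheta A\eta_2$, and there are two possibilities.
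\begin{itemize}
\item If $A=|\Delta V|$, then $\mathcal R\le C\vartheta^2|\Delta V|^pW_1W_2$.
\item If $A=|\Delta Z|$, then $|\Delta W|=|\eta_2\Delta Z+Z_1\Delta\eta|\ge\frac12A\eta_2$ for small $\vartheta$. Hence $\mathcal R\le C\vartheta^2k|\Delta W|^2$.
\end{itemize}
In both cases \eqref{eq:threeterms} is non-negative once $\vartheta=\vartheta(p,L)$ is small enough.
\end{proof}

\subsection{Energy estimate}

\begin{proposition}\label{prop:energy}
Let Assumption \ref{ass} hold, and let $\zeta=\zeta(x)\in[0,1]$ be Lipschitz and supported in $B'$. Then for all $\tau_1<\tau_2$ in $I$,
\begin{multline*}
\int_B\mfg(u,V)\zeta^p\,dx\Big|_{\tau_1}^{\tau_2}+\int_{\tau_1}^{\tau_2}\!\!\int_BHZ\zeta^p\,dx\,dt\\
\le C\int_{\tau_1}^{\tau_2}\!\!\iint_{B\times B}\frac{Z(x,t)Z(y,t)^{\mfp}(\zeta(x)-\zeta(y))_+^p}{|x-y|^{n+sp}}\,dx\,dy\,dt
+C\int_{\tau_1}^{\tau_2}\!\!\int_BZ^2\zeta^p\,dx\,dt .
\end{multline*}
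\end{proposition}

\begin{proof}
Since $b\ge0$, we have $0\le Z\le|u|+|a||v|$. Hence $\phi=Z\zeta^p$ and $Z^2\zeta^pV$ are admissible for a.e.\ $t$.

\medskip\noindent\textbf{Step 1: the time derivative.}
We use the convexity argument of \cite{AL}. From the definition of $\mfg$,
\[
\mfg(u_2,k)-\mfg(u_1,k)\le(u_2-k)_+\big(\beta(u_2)-\beta(u_1)\big),\qquad
\partial_k\mfg(u,k)=-(\beta(u)-\beta(k))_+ .
\]
Therefore, for $h>0$,
\begin{multline*}
\mfg(u(t),V(t))-\mfg(u(t-h),V(t-h))\\
\le Z(t)\big[\beta(u(t))-\beta(u(t-h))\big]-\int_{t-h}^t\partial_tV(\tau)\,\big(\beta(u(t-h))-\beta(V(\tau))\big)_+\,d\tau .
\end{multline*}
Multiply by $\zeta^p/h$ and integrate over $B\times(\tau_1+h,\tau_2)$. In the first term on the right, use \eqref{eq:weak} on $(t-h,t)$ with the test function $\phi(\cdot,t)$.

Now let $h\to0$. The map $t\mapsto\cE(u(t),\cdot)$ is $p'$-integrable with values in the dual of the space of admissible functions supported in $B'$, so its Steklov averages converge. The other terms converge because $u$ is bounded and belongs to $C(I;L^q(B))$. We obtain
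\[
\int_B\mfg(u,V)\zeta^p\,dx\Big|_{\tau_1}^{\tau_2}+\int_{\tau_1}^{\tau_2}\cE(u,\phi)\,dt
\le\int_{\tau_1}^{\tau_2}\!\!\int_B\big[fZ-\partial_tV\,(\beta(u)-\beta(V))_+\big]\zeta^p\,dx\,dt .
\]
Subtract the identity $\cE(V,\phi)=\int J(a)f_o\,\phi$ and use \eqref{eq:split}. This gives
\begin{equation}\label{eq:preenergy}
\int_B\mfg(u,V)\zeta^p\,dx\Big|_{\tau_1}^{\tau_2}+\int_{\tau_1}^{\tau_2}\Big[\int_BHZ\zeta^p\,dx+\cE_B(u,\phi)-\cE_B(V,\phi)\Big]dt\le0 .
\end{equation}

\noindent\textbf{Step 2: the diffusion.}
Test the equation for $V$ with $Z^2\zeta^pV$. By \eqref{eq:split} and Assumption \ref{ass}(d),
\[
\big|\cE_B(V,Z^2\zeta^pV)\big|\le C\int_BZ^2\zeta^p\,dx .
\]
Multiply the inequality of Lemma \ref{lem:algebra} by $K$ and integrate over $B\times B$. This bounds
\[
\cE_B(u,\phi)-\cE_B(V,\phi)+\mu\,\cE_B(V,Z^2\zeta^pV)
\]
from below by $-C$ times the double integral in the statement. Inserting both estimates in \eqref{eq:preenergy} completes the proof.
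\end{proof}

\subsection{Tail estimates}

\begin{lemma}\label{lem:tail}
Let Assumption \ref{ass} hold, and let $x\in B'$ with $Z(x,t)>0$. Suppose that $(u-V)(\cdot,t)\le P$ on a measurable set $S\subset\RR^n\setminus B$, where $P\ge0$ and $\Tail(P;B)\le L$. Then
\[
\int_S\big[J(\Delta u)-J(\Delta V)\big]K(x,y)\,dy\ge-C\Tail(P;B)^{\mfp}.
\]
\end{lemma}

\begin{proof}
For $y\in S$ we have $\Delta u\ge\Delta V-P(y)$. By \eqref{eq:J}, the bracket is at least
\[
-CP(y)^{\mfp}\big(L+|V(y,t)|+P(y)\big)^{p-1-\mfp}.
\]
Also $K(x,y)\le C|y-x_1|^{-n-sp}$. This proves the claim if $p\le2$. If $p>2$, apply H\"older's inequality with exponents $p-1$ and $\frac{p-1}{p-2}$.
\end{proof}

\section{Two lemmas for the difference of two solutions}

\subsection{De Giorgi iteration: a local comparison principle}

Fix $\vartheta=\vartheta(n,p,q,s)>0$ and $\gamma\ge1$ by requiring
\begin{equation}\label{eq:gamma}
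\vartheta\le\frac{\mfp}{\max\{q,2\}},\qquad\vartheta<\frac{p(1-s)}n,\qquad\gamma:=1+\frac{1-\mfp}{\vartheta}.
\end{equation}
Then $\gamma\ge1/\mfp\ge2-\mfp$. Moreover, $\gamma=1$ exactly when $p\ge2$.

\begin{lemma}\label{lem:degiorgi}
Let Assumption \ref{ass} hold. There is $\delta\in(0,1)$, depending only on the data, $L$ and $\sigma$, with the following property. Suppose that for some $\ve\in(0,1]$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $u(\cdot,t_1)\le V(\cdot,t_1)$ in $B$;
\item $H\ge\ve$ a.e.\ on $\{Z>0\}\cap(B'\times I)$;
\item $Z\le\delta\ve^\gamma$ and $Z\le L\ve(|u|+|V|)$ in $B\times I$.
\end{enumerate}
Then $u\le V$ in $B_\sigma(x_1)\times I$.
\end{lemma}

\begin{proof}
A dilation in $x$ alone replaces $\Lambda$ by $\Lambda\sigma^{-sp}$, so we may assume $B=B_2(0)$. Let $h=Z/\ve$, so that $0\le h\le\delta\ve^{\gamma-1}\le1$. Write $\bar q=\max\{q,2\}$ and $A=\ve^{\mfp-1}$. For $j\ge0$ define
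\[
r_j=1+2^{-j},\qquad Y_j=\sup_{t\in I}\int_{B_{r_j}}h^{\bar q}\,dx+\int_I\int_{B_{r_j}}h\,dx\,dt .
\]
Let $\zeta_j$ be a cut-off function that equals $1$ on $B_{r_{j+1}}$, vanishes for $|x|\ge1+\frac34\,2^{-j}$, and has Lipschitz constant $2^{j+2}$.

\medskip\noindent\textbf{Step 1: the energy inequality.}
Apply Proposition \ref{prop:energy} on $(t_1,\tau)$. The initial term vanishes by (a). Since $Z\le\delta\ve$, the last term is absorbed using (b) when $\delta$ is small. Divide by $\ve^2$ and use \eqref{eq:gbounds} to get
\begin{equation}\label{eq:dg}
c\int_Bh(x,\tau)^{\bar q}\zeta_j^p\,dx+\frac12\int_{t_1}^\tau\!\!\int_Bh\zeta_j^p\,dx\,dt
\le CA\int_{t_1}^\tau\!\!\int_{B_{r_j}}h(x,t)\,N_j(x,t)\,dx\,dt ,
\end{equation}
where
\[
N_j(x,t):=\int_B\frac{h(y,t)^{\mfp}(\zeta_j(x)-\zeta_j(y))_+^p}{|x-y|^{n+sp}}\,dy .
\]

\noindent\textbf{Step 2: estimate of $N_j$.}
By \eqref{eq:gamma}, the function $|y|^{p(1-s)-n}$ is locally in $L^{1/(1-\vartheta)}$, and $h^{\mfp/\vartheta}\le h^{\bar q}$. H\"older's inequality gives, for $x\in B$ and $i\ge0$,
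\[
\int_{B_{r_i}}h(y,t)^{\mfp}\big(1+|x-y|^{p(1-s)-n}\big)\,dy\le CY_i^\vartheta .
\]
Thus the points $y\in B_{r_j}$ contribute at most $C2^{jp}Y_j^\vartheta$ to $N_j$.

Now let $y\in B_{r_i}\setminus B_{r_{i+1}}$ with $0\le i<j$. Then $\zeta_j(y)=0$, and $|x-y|\ge2^{-i-3}$ whenever $\zeta_j(x)>0$. Altogether,
\[
N_j(x,t)\le C2^{jp}Y_j^\vartheta+C\zeta_j(x)^p\sum_{i<j}2^{i(n+sp)}Y_i^\vartheta .
\]
If the sum is small, its contribution to \eqref{eq:dg} is absorbed on the left. Hence there is a constant $C_2$ such that
\begin{equation}\label{eq:recursion}
C_2A\sum_{i<j}2^{i(n+sp)}Y_i^\vartheta\le1\quad\Longrightarrow\quad Y_{j+1}\le C_2A\,2^{jp}\,Y_j^{1+\vartheta}.
\end{equation}

\noindent\textbf{Step 3: induction.}
Let $\mathbf b=2^{(n+p+1)/\vartheta}$ and $Y_*=2|B|\,\delta\ve^{\gamma-1}$, so that $Y_0\le Y_*$. By the choice of $\gamma$, we have $AY_*^\vartheta=(2|B|\delta)^\vartheta$. We may therefore fix $\delta$, independently of $\ve$, so that $C_2AY_*^\vartheta\le1/(2\mathbf b)$.

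Suppose that $Y_i\le Y_*\mathbf b^{-i}$ for all $i\le j$. Then the sum in \eqref{eq:recursion} is at most $2Y_*^\vartheta$, and hence
\[
Y_{j+1}\le C_2AY_*^\vartheta\cdot Y_*\mathbf b^{-j}\le Y_*\mathbf b^{-j-1}.
\]
So $Y_j\to0$, which means that $h=0$ in $B_1\times I$.
\end{proof}

\subsection{Propagation of measure information backward in time}

\begin{lemma}\label{lem:backward}
Let Assumption \ref{ass} hold and let $\ve\in(0,2]$. Suppose that $Z\le L\ve\min\{1,|u|+|V|\}$ in $B\times I$, that $H\ge-L\ve^{\mfp}$ a.e., and that
\[
\int_{B_\sigma(x_1)}Z(x,t_2)\,dx\ge\ve/L .
\]
Then there is $c_1\in(0,\frac12]$, depending only on the data, $L$ and $\sigma$, such that
\[
\big|\{Z(\cdot,t)\ge c_1\ve\}\cap B\big|\ge c_1\qquad\text{for all }t\in I\text{ with }t_2-t\le c_1\ve^{1-\mfp}.
\]
\end{lemma}

\begin{proof}
Let $h=Z/\ve\le L$. Apply Proposition \ref{prop:energy} on $(t,t_2)$ with $\zeta=1$ on $B_\sigma(x_1)$, and divide by $\ve^2$. By \eqref{eq:gbounds},
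\[
C\int_Bh(x,t)^{\min\{q,2\}}dx\ge c\int_{B_\sigma(x_1)}h(x,t_2)^{\max\{q,2\}}dx-C\ve^{\mfp-1}(t_2-t).
\]
By Jensen's inequality, the first term on the right is bounded below by a positive constant. So is the whole right-hand side if $\ve^{\mfp-1}(t_2-t)$ is small. Since $h\le L$, the claim follows.
\end{proof}

\section{The boundary Harnack principle in arbitrary open sets}

By \eqref{eq:scaling}, we may take $(x_o,t_o)=(0,0)$ and $\varrho=M=1$. Then $\bar w=w:=w_{D\cap B_2}$, and $0\le w\le C$ by Lemma \ref{lem:sup}. Put $l=\max\{1,\frac1{q-1}\}$.

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{thm:parabolic}\textup{(i)}]
Fix $t^*\in[-\frac12,0]$, and let $A\ge1$ be large. Set
\[
\tau=\tfrac12\min\{1,A^{p-q}\},\qquad \hat u(x,t)=A^{-1}u(x,t^*+A^{q-p}t)\quad\text{for }t\in[-\tau,0].
\]
Then $|\hat u|\le1/A$ in $B_2$, $\Tail(\hat u;B_2)\le1/A$, and $|\hat f|\le A^{1-p}$. We compare $\hat u$ in $B=B_2$ with
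\[
V=w+b(t),\qquad b(t)=A^{-1}(|t|/\tau)^l .
\]
Assumption \ref{ass} holds with $f_o=1$ and with some $L\ge2$ independent of $A$. At time $-\tau$ we have $\hat u\le V$ in $B_2$.

We estimate the margin at a point where $\hat u>V$. There $b\le V<\hat u\le1/A$. By \eqref{eq:beta}, the time term in \eqref{eq:H} is bounded in modulus by $C|b'|A^{2-q}$ if $q\ge2$, and by $C|b'|b^{q-2}$ if $q<2$. In both cases it is at most
\[
CA^{1-q}/\tau\le C(A^{1-q}+A^{1-p}).
\]
Since $V\ge0$, Lemma \ref{lem:tail} applies with $P=|\hat u|$. Therefore
\[
H\ge1-C\big(A^{1-p}+A^{1-q}+A^{-\mfp}\big).
\]

Choose $A$, depending only on the data, so that $H\ge\frac12$ and $1/A\le\delta2^{-\gamma}$. As $Z\le|\hat u|\le1/A$, Lemma \ref{lem:degiorgi} applies with $\ve=\frac12$. It gives $\hat u(\cdot,0)\le w$ in $B_1$, that is, $u(\cdot,t^*)\le Aw$. The same argument applies to $-u$.
\end{proof}

\subsection{The lower bound}

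\begin{proof}[Proof of Theorem \ref{thm:parabolic}\textup{(ii)}]
Constants may now depend on $\kappa$.

\medskip\noindent\textbf{Step 1.}
There are $\tau,\kappa_1\in(0,1]$ such that
\begin{equation}\label{eq:kappa1}
f(x,t)+\int_{\RR^n}\frac{u(y,t)^{p-1}}{(1+|y|)^{n+sp}}\,dy\ge\kappa_1\qquad\text{a.e. in }B_2\times[-\tau,0].
\end{equation}
Under \eqref{eq:weighted}, this is the hypothesis. Under \eqref{eq:slice}, apply Lemma \ref{lem:backward} with $B=B_2$, $V=0$ and $\ve=1$; the bound $H\ge-C$ follows from Lemma \ref{lem:tail} with $P=u$. We get $|\{u(\cdot,t)\ge c_1\}\cap B_2|\ge c_1$ for $t\in[-c_1,0]$, which implies \eqref{eq:kappa1}.

\medskip\noindent\textbf{Step 2.}
Choose $\sigma\le\frac12$ with $|B_{2\sigma}|\le\kappa_1/2$. Fix $x_1\in B_1$ and let $B=B_{2\sigma}(x_1)$. Since $u\le1$ in $B$, \eqref{eq:kappa1} remains true with $\kappa_1/2$ in place of $\kappa_1$ if the integral is restricted to $\RR^n\setminus B$.

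For a small $a_o\in(0,1)$, let $a(t)=a_o(1+t/\tau)^l$ on $[-\tau,0]$. We use Assumption \ref{ass} for the pair $(-u,-aw)$. Then $Z=(aw-u)_+\le Ca_o$, and $Z=0$ at time $-\tau$. Where $Z>0$, the margin is
\[
H=f-a^{p-1}-a'w\,\frac{\beta(aw)-\beta(u)}{aw-u}
+\int_{\RR^n\setminus B}\big[J(u(y)-u(x))-J(aw(y)-aw(x))\big]K\,dy .
\]
At such a point $0\le u(x)\le Ca_o$, so the bracket is at least $2^{1-p}u(y)^{p-1}-Ca_o^{p-1}$. Also $K(x,y)\ge c(1+|y|)^{-n-sp}$. The time term is at most $Ca'a^{q-2}w^{q-1}\le Ca_o^{q-1}$ in modulus. Hence there is $\ve\in(0,1]$, independent of $a_o$, such that
\[
H\ge2\ve-C\big(a_o^{p-1}+a_o^{q-1}\big).
\]

\noindent\textbf{Step 3.}
Take $L\ge1/\ve$, so that the second condition in Lemma \ref{lem:degiorgi}(c) is automatic. Then choose $a_o$ so small that $H\ge\ve$ and $Z\le\delta\ve^\gamma$. The lemma gives $u(\cdot,0)\ge a_ow$ in $B_\sigma(x_1)$. Finitely many such balls cover $B_1$.
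\end{proof}

\subsection{Stationary solutions}

\begin{proof}[Proof of Theorem \ref{thm:elliptic}]
We may assume $N>0$. By Lemma \ref{lem:sup} with $r=2\varrho$, the bounds \eqref{eq:size} hold with $M=C_3N\varrho^{sp/(p-1)}$, for some $C_3=C_3(n,p,s,\Lambda)>1$. Condition \eqref{eq:weighted} then holds with $\kappa=C_3^{1-p}$. Regard $u$ as a time-independent solution of \eqref{eq:main} with $q=2$, and apply both parts of Theorem \ref{thm:parabolic}.
\end{proof}

\section{Reduction of oscillation for Theorem \ref{thm:quotient}}

We keep the normalisation of the previous section and assume \eqref{eq:geometry}. From now on, constants may depend on the number $\kappa$ in \eqref{eq:geometry}.

\subsection{The size of the torsion function}

For $0<r\le\frac12$, define
\[
T(r):=1+\int_{\RR^n}\frac{w(y)^{p-1}}{(r+|y|)^{n+sp}}\,dy,\qquad\Phi(r):=\big(r^{sp}T(r)\big)^{\frac1{p-1}}.
\]
The function $T$ is non-increasing. Since $w\le C$, we have $1\le T(r)\le Cr^{-sp}$.

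\begin{lemma}\label{lem:torsion}
There is $\alpha_o>0$ such that, for $0<r\le\frac12$ and $0<\lambda\le1$,
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\fint_{B_r}w\ge c\,\Phi(r)$;
\item $T(\lambda r)\ge c\lambda^{-\alpha_o}T(r)$;
\item $\sup_{B_{\lambda r}}w+\Phi(\lambda r)\le C\lambda^{\alpha_o}\Phi(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sup}, $w\le C\Phi(r)$ in $B_r$.

\medskip\noindent\textbf{Step 1: proof of (a).}
Let $U\subset D\cap B_r$ be a ball of radius $\kappa r$. Theorem \ref{thm:elliptic} gives, in $B_r$,
\[
w\ge cT(r)^{\frac1{p-1}}w_{D\cap B_{2r}}\ge cT(r)^{\frac1{p-1}}w_U .
\]
For a standard bump function $\phi\in C_c^\infty(U)$, H\"older's inequality gives
\[
\Big(\int\phi\Big)^p=\cE(w_U,\phi)^p\le\cE(w_U,w_U)^{p-1}\cE(\phi,\phi)=\Big(\int w_U\Big)^{p-1}\cE(\phi,\phi).
\]
Hence $\int w_U\ge cr^{n+sp/(p-1)}$, and (a) follows.

\medskip\noindent\textbf{Step 2: proof of (b).}
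By (a) and the upper bound, $w\ge c\Phi(r)$ on a fixed portion of $B_r$. Therefore
\[
T(r/2)-T(r)\ge cr^{-sp}\fint_{B_r}w^{p-1}\ge cT(r).
\]
Iterating this gives (b).

\medskip\noindent\textbf{Step 3: proof of (c).}
Let $\varrho_j=4^{-j}r$ and $M_j=(1-\nu)^jA\,\Phi(r)$. Here $A$ is large, and $\nu>0$ is small with $(1-\nu)^{p-1}\ge2^{-sp}$. We claim that $w\le M_j$ in $B_{\varrho_j}$. This is true for $j=0$. If it is true up to the index $j$, then
\[
\frac{\Tail((w-M_j)_+;B_{\varrho_j})^{p-1}+\varrho_j^{sp}}{M_j^{p-1}}
\le C\sum_{k\ge1}4^{-ksp}\big((1-\nu)^{-k}-1\big)^{p-1}+CA^{1-p}.
\]
The right-hand side tends to $0$ as $\nu\to0$ and $A\to\infty$.

By Lemma \ref{lem:sup}, $w$ is a subsolution with right-hand side $1$. By \eqref{eq:geometry}, it vanishes on a portion $\kappa$ of $B_{\varrho_j/2}$. Thus, for suitable $\nu$ and $A$, Theorem \ref{thm:cozzi}(b) gives the claim for $j+1$. This proves the bound for $\sup_{B_{\lambda r}}w$. The bound for $\Phi(\lambda r)$ then follows from (a) at the radius $\lambda r$.
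\end{proof}

\subsection{One step of the reduction}

Fix $r\le\frac12$, rescale the kernel and the set by $r$, and let $v(x)=w(rx)/\Phi(r)$. Then $v$ vanishes on $B_1\setminus D$ and solves $\cL v=f_o:=1/T(r)$ in $D\cap B_1$. Lemma \ref{lem:torsion} gives, uniformly in $r$,
\begin{equation}\label{eq:v}
0\le v\le C\lambda^{\alpha_o}\ \text{ in }B_\lambda\ \text{ for }\lambda\le1,\qquad\Tail(v;B_1)\le C,\qquad\int_{B_{1/2}}v\ge c .
\end{equation}

\begin{proposition}\label{prop:osc}
There are $\sigma,\eta\in(0,\frac14)$, depending only on the data and $\kappa$, with the following property. Let $u$ be a weak solution of \eqref{eq:main} in $(D\cap B_1)\times[-1,0]$ that vanishes on $B_1\setminus D$. Let $a^-<a^+$ satisfy $\max\{|a^-|,|a^+|\}=1$, and put
\[
\ve=a^+-a^-,\qquad R=(u-a^+v)_++(a^-v-u)_+ .
\]
Suppose that $R=0$ in $B_1\times[-1,0]$, and that for a.e.\ $t\in[-1,0]$
\begin{equation}\label{eq:smallness}
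f_o+\|f(\cdot,t)\|_{L^\infty(B_1)}+\Tail(R(\cdot,t);B_1)^{\mfp}\le\eta\ve .
\end{equation}
Then one of the inequalities
\[
u\le(a^+-\eta\ve^\gamma)\,v,\qquad u\ge(a^-+\eta\ve^\gamma)\,v
\]
holds throughout $B_\sigma\times[-\eta\ve^{1-\mfp},0]$.
\end{proposition}

\begin{proof}
We have $\ve\le2$. The normalisation leaves two cases, near zero and away from zero:
\begin{equation}\label{eq:cases}
\text{either}\quad\ve\ge\tfrac12,\qquad\text{or}\quad|a|\ge\tfrac12\ \text{ for all }a\in[a^-,a^+].
\end{equation}
In both cases, for $a\in[a^-,a^+]$,
\begin{equation}\label{eq:relative}
|u-av|\le\ve v\quad\text{and}\quad|u-av|\le2\ve(|u|+|av|)\qquad\text{in }B_1\times[-1,0].
\end{equation}

\noindent\textbf{Step 1: an alternative at the top time.}
The non-negative functions $a^+v-u$ and $u-a^-v$ add up to $\ve v$ in $B_1$. By \eqref{eq:v}, after replacing $u$ by $-u$ if necessary, we may assume that
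\[
\int_{B_{1/2}}(a^+v-u)(x,0)\,dx\ge c\ve .
\]
Consider the pair $(-u,-a^+v)$ in $B=B_1$. Outside $B_1$ we have $a^+v-u\le\ve v+R$. Hence Lemma \ref{lem:tail} and \eqref{eq:smallness} give $H\ge-C\ve^{\mfp}$. By \eqref{eq:relative}, Lemma \ref{lem:backward} applies. With $\tau=c_1\ve^{1-\mfp}\le1$, it shows that the sets
\[
E_t=\{y\in B_1:\ a^+v(y)-u(y,t)\ge c_1\ve\}
\]
satisfy $|E_t|\ge c_1$ for $t\in[-\tau,0]$.

On $E_t$ we have $v\ge c_1$. Using \eqref{eq:v}, fix $\sigma$ so that $v\le c_1/2$ in $B_{2\sigma}$. In particular, $E_t\cap B_{2\sigma}=\emptyset$.

\medskip\noindent\textbf{Step 2: the comparison function.}
Let $m=\min\{q-1,1\}$ and $\beta_*(\xi)=|\xi|^{m-1}\xi$. For a small $\delta_o>0$, define $a(t)$ on $[-\tau,0]$ by
\[
\beta_*(a(t))=\beta_*(a^+)-\delta_o\ve^\gamma(1+t/\tau).
\]
Since $\beta_*^{-1}\in C^1$, we have $a\in C^1$ and $0\le a^+-a(t)\le C\delta_o\ve^\gamma\le\ve$.

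We now use Assumption \ref{ass} for $u$ and $V=a(t)v$ in $B=B_{2\sigma}$. Here $Z\le C\delta_o\ve^\gamma$ in $B\times[-\tau,0]$, and $Z=0$ in $B$ at time $-\tau$.

\medskip\noindent\textbf{Step 3: the margin.}
Let $x\in B'$ and $Z(x,t)>0$. We estimate the terms of \eqref{eq:H}.

For $y\in E_t$ and small $\delta_o$, we have $V(y,t)-u(y,t)\ge c_1\ve/2$. Hence $\Delta u\ge\Delta V+c_1\ve/2$. Moreover $|\Delta v|\ge c_1/2$, so \eqref{eq:cases} gives $c\le|\Delta V|+\ve\le C$. By \eqref{eq:J},
\[
\int_{E_t}\big[J(\Delta u)-J(\Delta V)\big]K\,dy\ge2c_2\ve ,
\]
where $c_2\in(0,\frac12]$ does not depend on $\delta_o$ or $\eta$.

On the rest of $\RR^n\setminus B$ we have $u-V\le C\delta_o\ve^\gamma v+R$. By Lemma \ref{lem:tail} and $\gamma\mfp\ge1$, this region contributes at least $-C(\delta_o^{\mfp}+\eta)\ve$. The terms containing $f_o$ and $f$ contribute at least $-\eta\ve$.

By \eqref{eq:beta}, the time term is bounded in modulus by $C|a'|$ if $q\ge2$, and by $C|a'||a|^{q-2}v^{q-1}$ if $q<2$. Since $\gamma\ge2-\mfp$, in both cases it is at most
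\[
C|(\beta_*(a))'|=C\delta_o\ve^\gamma/\tau\le C\delta_o\ve .
\]
Altogether,
\[
H\ge\big(2c_2-C\delta_o^{\mfp}-C\eta\big)\ve\ge c_2\ve
\]
if $\delta_o$ and $\eta$ are small.

\medskip\noindent\textbf{Step 4: conclusion.}
Apply Lemma \ref{lem:degiorgi} with $c_2\ve$ in place of $\ve$. By \eqref{eq:relative}, the second condition in (c) holds once $L\ge2/c_2$. The first holds after a final reduction of $\delta_o$. We obtain $u\le a(t)v$ in $B_\sigma\times[-\tau,0]$.

For $t\ge-\tau/2$ we have $\beta_*(a^+)-\beta_*(a(t))\ge\frac12\delta_o\ve^\gamma$. In the second case of \eqref{eq:cases}, $\beta_*$ is $2$-Lipschitz on $[a^-,a^+]$. In the first case, $\ve^\gamma$ is comparable to $1$ and $\beta_*$ is uniformly continuous. Either way $a^+-a(t)\ge c\ve^\gamma$, and the proposition follows after reducing $\eta$.
\end{proof}

\section{Completing the proofs}

\begin{proof}[Proof of Theorem \ref{thm:quotient}]
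By Theorem \ref{thm:parabolic}(i), there is $C_o\ge1$ such that $|u|\le C_ow$ in $B_1\times[-\frac12,0]$.

\medskip\noindent\textbf{Step 1: the sequences.}
Let $\lambda$, $\nu$ and $r_0\le\frac12$ be small positive numbers, fixed below. We require $\nu\le\eta$ and $(1-\nu)^\gamma\ge\frac12$. Put $\omega_0=2C_o$ and
\[
e_j=\omega_j\Big(\frac{\omega_j}{\omega_0}\Big)^{\gamma-1},\qquad
\omega_{j+1}=\omega_j-\nu e_j,\qquad
r_{j+1}=\lambda\Big(\frac{\omega_j}{\omega_0}\Big)^{\frac{1-\mfp}{\alpha_o}}r_j .
\]
Then $e_j\le2e_{j+1}$, and consequently
\begin{equation}\label{eq:omega}
\omega_j\ge e_j\ge2^{-j}\omega_0,\qquad\omega_i-\omega_j\le\nu\,2^{j-i+1}e_j\quad\text{for }i<j .
\end{equation}
By Lemma \ref{lem:torsion}(b), we may take $\lambda\le\sigma$ so small that
\begin{equation}\label{eq:Tgrowth}
T(r_{j+1})\ge4^pT(r_j)\qquad\text{for all }j .
\end{equation}

We shall construct nested intervals $[a_j^-,a_j^+]$ of length $\omega_j$, starting from $a_0^\pm=\pm C_o$. Given such an interval, set
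\[
\mu_j=\max\{|a_j^-|,|a_j^+|\},\qquad\ve_j=\frac{\omega_j}{\mu_j},\qquad
\theta_j=\big(\mu_j\Phi(r_j)\big)^{q-p}r_j^{sp}=\frac{\mu_j^{q-p}\,\Phi(r_j)^{q-1}}{T(r_j)} .
\]
Note that $2^{-j}\le\mu_j\le C_o$, that $\ve_j\ge\omega_j/\omega_0\ge2^{-j}$, and that $e_j\le\mu_j\ve_j^\gamma$. We claim that the intervals can be chosen so that $\theta_j$ decreases and
\begin{equation}\label{eq:claim}
a_j^-w\le u\le a_j^+w\qquad\text{in }Q_j:=B_{r_j}\times[-\theta_j,0].
\end{equation}
Since $T(r)\to\infty$ as $r\to0$, we have $\theta_0\le\frac12$ for small $r_0$. So \eqref{eq:claim} holds for $j=0$, even with $B_1$ in place of $B_{r_0}$.

\medskip\noindent\textbf{Step 2: the tail condition.}
Assume \eqref{eq:claim} up to the index $j$. Rescale by \eqref{eq:scaling} with $r=r_j$ and $A=\mu_j\Phi(r_j)$, and take $a^\pm=a_j^\pm/\mu_j$. We check \eqref{eq:smallness} for the rescaled quantities $\hat f$ and $\hat R$. By \eqref{eq:Tgrowth},
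\[
f_o+|\hat f|\le\frac{1+\mu_j^{1-p}}{T(r_j)}\le\frac{2\ve_j}{T(r_0)} .
\]

In the original variables, let $R=(u-a_j^+w)_++(a_j^-w-u)_+$ and $t\in[-\theta_j,0]$. For $i\le j$ we have $R\le(\omega_i-\omega_j)w$ in $B_{r_i}$, and for $i=0$ this holds in all of $B_1$. Outside $B_1$ we have $R\le|u|+C_ow$. Using \eqref{eq:omega} and \eqref{eq:Tgrowth}, we find
\begin{align*}
\big(\mu_j\Tail(\hat R;B_1)\big)^{p-1}
&=\frac1{T(r_j)}\int_{\RR^n\setminus B_{r_j}}\frac{R^{p-1}}{|y|^{n+sp}}\,dy\\
&\le C\sum_{i<j}(\omega_i-\omega_j)^{p-1}\frac{T(r_{i+1})}{T(r_j)}+\frac C{T(r_j)}
\le C\Big(\nu^{p-1}+\frac1{T(r_0)}\Big)e_j^{p-1}.
\end{align*}
Here $C$ does not depend on $j$, $\lambda$, $\nu$ or $r_0$. Also $(e_j/\mu_j)^{\mfp}\le\ve_j^{\gamma\mfp}\le C\ve_j$. Hence \eqref{eq:smallness} holds if $\nu$ and $r_0$ are small.

\medskip\noindent\textbf{Step 3: the next cylinder.}
We have $\nu e_j\le\eta\mu_j\ve_j^\gamma$. Proposition \ref{prop:osc} therefore allows us to move one endpoint of $[a_j^-,a_j^+]$ inward by $\nu e_j$. The new bounds are valid in
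\[
B_{\sigma r_j}\times[-\eta\ve_j^{1-\mfp}\theta_j,0].
\]
The new interval satisfies $\frac12\mu_j\le\mu_{j+1}\le\mu_j$. By Lemma \ref{lem:torsion}(b) and (c),
\[
\frac{\theta_{j+1}}{\theta_j}\le C\Big(\frac{r_{j+1}}{r_j}\Big)^{\alpha_o}\le C\lambda^{\alpha_o}\ve_j^{1-\mfp}\le\eta\ve_j^{1-\mfp}<1
\]
if $\lambda$ is small. This proves \eqref{eq:claim} for $j+1$.

\medskip\noindent\textbf{Step 4: the modulus.}
If $p\ge2$, then $\omega_j=(1-\nu)^j\omega_0$ and $r_j=\lambda^jr_0$.

If $p<2$, then $(\omega_j/\omega_0)^{1-\gamma}$ increases by at least $(\gamma-1)\nu$ at each step. Hence $\omega_j\le C(1+j)^{-1/(\gamma-1)}$. In this case \eqref{eq:omega} also gives $\log(1/r_j)\le C(1+j)^2$.

In both cases the intervals shrink to a number $\psi$ with $|\psi|\le C_o$, and
\[
|u-\psi w|\le\omega_jw\qquad\text{in }Q_j .
\]
We have $r_j\le\mu_j\le C_o$, $\Phi(r)\ge r^{sp/(p-1)}$ and $T(r)\le Cr^{-sp}$. So there is a constant $k\ge1$ with $\theta_j\ge r_j^k$ for all $j$.

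Let $d=|x|+|t|>0$. If $d\ge r_0^k$, the asserted estimate follows from $|u-\psi w|\le2C_ow$. Otherwise, choose $j$ with $r_{j+1}^k\le d<r_j^k$. Then $(x,t)\in Q_j$, and the bounds above give $\omega_j\le C\varpi(d)$ for a suitable $\alpha>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:liouville}]
Take $x_o=0$, and let $u_1,u_2$ be two such solutions. For each $\varrho$, let $M_i$ be the number chosen for $u_i$ in the proof of Theorem \ref{thm:elliptic}. That theorem gives $M_i\bar w\le Cu_i$ in $B_\varrho$. By Theorem \ref{thm:quotient}, there are numbers $\psi_i=\psi_i(\varrho)$ such that
\[
|u_i(x)-\psi_i\bar w(x)|\le C\,\varpi(|x|/\varrho)\,u_i(x)\qquad\text{in }B_\varrho ,
\]
with $C$ independent of $\varrho$. Thus $\psi_i\bar w\to u_i$ a.e.\ as $\varrho\to\infty$ through the integers. The product $\psi_1\bar w(x)\,\psi_2\bar w(y)$ is symmetric in $x$ and $y$. In the limit, $u_1(x)u_2(y)=u_1(y)u_2(x)$ for a.e.\ $x,y\in\RR^n$, which is the claim.
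\end{proof}

\end{document}
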